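\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}^W}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title[Ext branching laws]{Ext branching law for $p$-adic $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$: a formula in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-Archimedean local field and $G_n=\mathrm{GL}_n(F)$. For arbitrary irreducible smooth representations $\pi$ of $G_{n+1}$ and $\pi'$ of $G_n$, and every $i$, we prove a formula for
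\[ \dim \Ext^i_{G_n}(\pi,\pi') \]
in terms of Langlands parameters. The dimension is the multiplicity of an intersection complex in the weight filtration of one explicit complex of mixed Hodge modules. The case $i=0$ is the quotient branching problem, which was solved by K.~Y.~Chan.

The key step identifies the module governing the restriction with a module of polynomials satisfying wheel conditions. As an application, we give a closed criterion for Ext non-vanishing between Arthur type representations, provided that in each summand of the parameters the Deligne $\mathrm{SL}_2$-factor has dimension at least that of the Arthur $\mathrm{SL}_2$-factor. This answers a question of Gan, Gross and Prasad in that range.
\end{abstract}
\maketitle

\part{Introduction}

\section{Background}

Let $F$ be a non-Archimedean local field, and embed $G_n=\mathrm{GL}_n(F)$ in $G_{n+1}$ by $g\mapsto\mathrm{diag}(g,1)$. Let $\pi$ and $\pi'$ be irreducible smooth complex representations of $G_{n+1}$ and $G_n$. The Ext branching problem, posed by D.~Prasad \cite{Pr18}, is to compute $\Ext^i_{G_n}(\pi,\pi')$. The closest earlier results are the following.

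\begin{enumerate}
\item For $i=0$, the dimension is at most one \cite{AGRS10}. Chan \cite{Ch22+} proved that it is one exactly when $(\pi,\pi')$ is a generalized Gan--Gross--Prasad (GGP) relevant pair; see also \cite{Pa25}.
\item The alternating sum of the dimensions is $1$ if both representations are generic, and $0$ otherwise \cite{Pr18}.
\item The higher Ext groups vanish for generic $\pi$ and $\pi'$, by Chan--Savin \cite{CS21}. Chan \cite{Ch23} extended this to a standard module and the dual of a standard module.
\item Gan, Gross and Prasad \cite[Remark 5.8]{GGP20} asked when some Ext group is non-zero for a pair of Arthur type. Chan \cite{Ch22} studied pairs with a generic member. Qadri \cite{Qa24} answered the question for products of discrete series and their Aubert--Zelevinsky duals. Chan--Qadri \cite{CQ26} proved that a condition called strong Ext relevance is always sufficient; it is known not to be necessary.
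\end{enumerate}

The introduction of \cite{Ch22+} lists the higher Ext groups of general irreducible representations as an open problem, both for non-vanishing and for dimensions. We give a formula for these dimensions with no hypothesis on $\pi$, $\pi'$, $i$ or $F$.

\section{The branching complex}

\subsection{Basic notations}
We follow \cite{Ze80,Ch22+}. Put $\nu=|\det|_F$. A segment is a set $\Delta=[a,b]_\rho=\{\nu^a\rho,\nu^{a+1}\rho,\ldots,\nu^b\rho\}$ with $\rho$ irreducible cuspidal, and $\St(\Delta)$ is its generalized Steinberg representation. A multisegment $\m$ has a standard module $\lambda(\m)$, with Langlands quotient $\St(\m)$. We write $\theta(g)=g^{-t}$. The right and left Bernstein--Zelevinsky (BZ) derivatives are $\pi^{(k)}$ and ${}^{(k)}\pi=\theta(\theta(\pi)^{(k)})$.

\subsection{The space of parameters}
Let $V=\bigoplus_\rho V_\rho$ be a complex vector space graded by irreducible cuspidal representations, with $\dim V_\rho$ the multiplicity of $\rho$ in the cuspidal support of $\pi$. Define $V'$ from $\pi'$ in the same way. Put
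\[ E_V=\bigoplus_\rho\Hom(V_\rho,V_{\nu^{-1}\rho}),\qquad E=E_V\times E_{V'},\qquad \cG=\prod_\rho \mathrm{GL}(V_\rho)\times\mathrm{GL}(V'_\rho). \]
The graded Jordan blocks of an element of $E_V$ are segments. Thus the $\cG$-orbits $O(\m,\n)$ in $E$ are indexed by the pairs of multisegments with the given supports. If $\pi=\St(\m)$ and $\pi'=\St(\n)$, we write $O(\pi,\pi')=O(\m,\n)$. Let $\IC(O)$ be the intersection complex of $\overline O$.

\begin{definition}
Let $H=\bigoplus_\rho\Hom(V_\rho,V'_{\nu^{1/2}\rho})$ and
\[ Z=\{(x,y,A)\in E\times H: Ax=yA\}, \]
with projection $p:Z\to E$. The \emph{branching complex} is $K=p_!\Q_Z$, viewed in Saito's derived category of mixed Hodge modules on $E$ \cite{Sa90}.
\end{definition}

Over $O=O(\m,\n)$, the map $p$ is a vector bundle of rank
\[ h(O)=\sum_{\Delta\in\m,\ \Delta'\in\n}h(\Delta,\Delta'). \]
Here $h(\Delta,\Delta')=1$ if $\nu^{1/2}\Delta=[a,b]_\rho$ and $\Delta'=[c,d]_\rho$ for some $\rho$ and some integers $a\le c\le b\le d$. Otherwise $h(\Delta,\Delta')=0$.

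Each perverse cohomology $\pH^j(K)$ has a weight filtration. We write $[\Gr_k\pH^j(K):\IC(O)]$ for the multiplicity of $\IC(O)$ in the perverse sheaf underlying its graded piece of weight $k$.

\section{Main results and techniques}

\subsection{Main results}

\begin{theorem}\label{thm main}
For all irreducible representations $\pi$ of $G_{n+1}$ and $\pi'$ of $G_n$, and all $i\geq0$,
\[ \dim\Ext^i_{G_n}(\pi,\pi')=\sum_{j}\big[\Gr_{j-i}\,\pH^j(K):\IC(O(\pi,\pi'))\big]. \]
\end{theorem}

The formula has an algebraic counterpart. Let $R$ be the quiver Hecke algebra of $(V,V')$, with simple modules $S_O$ (Section \ref{s klr}). Let $\mathbb W$ be the wheel module (Definition \ref{def wheel}); it is a direct sum of explicit intersections of linear ideals in polynomial rings.

\begin{theorem}\label{thm wheel}
For $\pi$, $\pi'$ and $i$ as above, $\Ext^i_{G_n}(\pi,\pi')$ is dual to $\Tor_i^R(S_{O(\pi,\pi')},\mathbb W)$.
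\end{theorem}

For a unitary cuspidal $\rho$, let $u_\rho(a,b)$ be the unitary Speh representation whose Langlands data consist of $b$ segments of length $a$. A representation of Arthur type is a product $\pi=\times_i u_{\rho_i}(a_i,b_i)$. Let $[a]$ be the $a$-dimensional irreducible representation of $\mathrm{SL}_2(\C)$, with $[0]=0$, and identify $\rho_i$ with its parameter. Put
\[ \mathrm d(\pi)=\bigoplus_i\rho_i\boxtimes([a_i]\otimes[b_i]),\qquad \mathrm d^-(\pi)=\bigoplus_i\rho_i\boxtimes([a_i]\otimes[b_i-1]). \]
These are the restrictions to the diagonal $\mathrm{SL}_2$ of the Arthur parameters of $\pi$ and of its shifted highest derivative.

\begin{theorem}\label{thm arthur}
Let $\pi$ and $\pi'$ be Arthur type representations of $G_{n+1}$ and $G_n$ all of whose factors $u_\rho(a,b)$ satisfy $a\geq b$. Then $\Ext^i_{G_n}(\pi,\pi')\neq0$ for some $i$ if and only if
\begin{equation}\label{eq criterion}
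\mathrm d^-(\pi)\subset \mathrm d(\pi')\quad\text{and}\quad \mathrm d^-(\pi')\subset \mathrm d(\pi).
\end{equation}
\end{theorem}

Some remarks follow.
\begin{itemize}
\item By the main theorem of \cite{Ch22+}, the case $i=0$ of Theorem \ref{thm main} is a geometric form of generalized GGP relevance. Our proofs do not use that theorem.
\item The complex $K$ is an external product over cuspidal lines. Hence $\sum_i\dim\Ext^i_{G_n}(\pi,\pi')\,t^i$ is a product over lines, and each factor depends only on the endpoints of the segments.
\item Theorem \ref{thm main} is a geometric formula and not a combinatorial rule. Its graded Euler characteristic is computed by Kazhdan--Lusztig polynomials (Corollary \ref{cor euler}).
\item The hypothesis $a\ge b$ cannot be dropped from Theorem \ref{thm arthur}: for $n\geq2$, the trivial representations violate (\ref{eq criterion}). Theorem \ref{thm main} covers the remaining Arthur type pairs, but we have not reduced it to a closed criterion for them.
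\end{itemize}

\subsection{Examples}
\begin{enumerate}
\item Let $\pi$ be trivial and let $\pi'$ be the Steinberg representation. Fix $y$ in the open orbit. Then $E_V=\C^n$, the orbit of $\pi$ is the origin, and $h$ is the characteristic function of the union $D$ of the coordinate hyperplanes. So $K$ is an extension of $\Q_D[-2](-1)$ by $j_!\Q_{\C^n\setminus D}$. The skyscraper sheaf at the origin occurs once in each, with (degree, weight) equal to $(n+1,2)$ and $(n,0)$. Thus $\Ext^i$ is $\C$ for $i=n-1,n$ and zero otherwise, in agreement with the known cohomology of the Steinberg representation.
\item Let $a>b\geq2$, $\pi=u_1(a,b)$ and $\pi'=u_1(a-1,b)\times\sigma$, with $\sigma$ a unitary cuspidal representation of $G_{b-1}$. Then (\ref{eq criterion}) holds, so some Ext group is non-zero. This pair is not strongly Ext relevant in the sense of \cite{Qa24,CQ26}.
\end{enumerate}

\subsection{Techniques}
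\begin{enumerate}
\item \textbf{Relative Langlands duality.} The variety $Z$ is suggested by the Hamiltonian space dual to the Rankin--Selberg variety \cite{BZSV24}. For $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, Shtotland \cite{Sh26} realized the Iwahori--Hecke module on the dual side, and used weights to study distinction. Our comparison of the two sides goes through a rigidity statement, Proposition \ref{prop rigid}.
\item \textbf{Wheel conditions.} These conditions, and the method of specializing variables along strings, come from shuffle algebras and double affine Hecke algebras; see \cite{FHHSY09,Kas05}.
\item \textbf{Rankin--Selberg integrals in families.} We use them in the manner of \cite{CPS17,Mo16}. As in \cite{Ch22+}, they are combined with multiplicity one for standard modules \cite{Ch23}.
\item \textbf{Weight complexes.} Bondarko's construction \cite{Bo10} turns $K$ into a projective resolution.
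\end{enumerate}

\section{Outline of proofs}
Let $\Gamma$ be the polynomial representation of $R$. It corresponds to the Whittaker functor. Section \ref{s wheel} shows that a map to $\Gamma$ is an isomorphism onto $\mathbb W$ if, on each family of standard modules, it is multiplication by a prescribed polynomial.

We apply this twice. In Section \ref{s rs}, the source is the module of $G_n$-coinvariants, and the polynomial is a ratio of $L$-factors. In Section \ref{s geom}, the source is built from $K$, and the same polynomial is an Euler class. This gives Theorems \ref{thm wheel} and \ref{thm main}.

Necessity in Theorem \ref{thm arthur} follows from cuspidal supports. For sufficiency, we evaluate the graded Euler characteristic at the reciprocal of a prime power, where it becomes a multiple of the squared norm of a non-zero function.

\part{The wheel module}

\section{Quiver Hecke algebras}\label{s klr}
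This section collects known results. Ext groups of sheaves are taken in the $\cG$-equivariant constructible derived category, with complex coefficients.

\subsection{The algebra}
A \emph{word} $w=(\rho_1,\ldots,\rho_l;\rho'_1,\ldots,\rho'_m)$ is an ordering of each of the two cuspidal supports. Let $\widetilde E_w$ be the variety of points of $E$ together with stable complete graded flags in $V$ and $V'$, whose successive quotients have the degrees listed in $w$. Let $L$ be the sum over $w$ of the direct images on $E$ of the constant sheaves of $\widetilde E_w$.

The algebra $R=\Ext^*(L,L)$ is a tensor product of quiver Hecke algebras of type A \cite{VV11}. It contains idempotents $e_w$ and polynomial rings $\C[X_1,\ldots,X_l,Y_1,\ldots,Y_m]e_w$. It is finite over the central subring $\mathcal Z=H^*_\cG(\mathrm{pt})$. A hat denotes completion with respect to the grading.

The stabilizers in $\cG$ are connected, and every $\IC(O)$ occurs in $L$. The left modules $P_O=\Ext^*(\IC(O),L)$ are the indecomposable projectives. The open orbit gives
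\[ \Gamma=\Ext^*(\Q_E,L)=\bigoplus_w\C[X,Y]\,1_w. \]
Let $S_O$ be the simple graded right module with $S_O\otimes_RP_O=\C$. If $C$ is a finite sum of shifted intersection complexes, then
\begin{equation}\label{eq mult}
S_O\otimes_R\Ext^*(C,L)=\bigoplus_k\Hom(\pH^k(C),\IC(O)),
\end{equation}
naturally in $C$; see \cite[Chapter 8]{CG97} and \cite{Kat14}. The stalks of $L$ and of $\IC(O)[-\dim O]$ vanish in odd degrees, and are pure of weight $j$ in degree $j$ \cite{Lu90,Ze85}.

\subsection{Standard modules}
Let $O=O(\m,\n)$, and let $T_O\subset\cG$ be the torus scaling the Jordan blocks of a point of $O$. The ring $A_O=H^*_{T_O}(\mathrm{pt})$ is a polynomial ring with one variable $z_\Delta$ for each member of $\m\sqcup\n$.

To $\Delta$ attach the module $\C[z_\Delta]$, supported on the increasing word of $\Delta$, on which every polynomial generator acts by $z_\Delta$. Let $M_O$ be the right $R$-module induced from these modules, in the order used for $\lambda(\m)$ and $\lambda(\n)$. The ring $\mathcal Z$ acts on it through the restriction map $\mathcal Z\to A_O$. Let $\overline M_O$ be its fibre at $z=0$.

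A \emph{shuffle} $\sigma$ of $O$ into $w$ distributes the letters of the two halves of $w$ among the members of $\m$ and of $\n$ respectively, so that each segment is spelled in increasing order. It gives a homomorphism $\sigma:\C[X,Y]\to A_O$, sending each variable to the variable of its segment. We use three facts; see \cite{Ze80}, \cite[Section 3]{BKM14} and \cite{Kat14}.

\begin{enumerate}
\item[(M1)] $M_Oe_w$ has an $A_O$-basis indexed by the shuffles. A polynomial $f$ acts on it by a triangular matrix with diagonal entries $\sigma(f)$. The module $M_O$ becomes simple over the fraction field of $A_O$.
\item[(M2)] $\overline M_O$ has head $S_O$. Its other composition factors are $S_{O'}$ with $O\subset\overline{O'}$ and $O'\neq O$. The simple module of the open orbit occurs exactly once. In particular, $M_O\otimes_R\Gamma\cong A_O$.
\item[(M3)] List the orbits $O_1,\ldots,O_N$ by non-increasing dimension. There are right ideals $R=R_0\supset\cdots\supset R_N=0$ such that $R_{k-1}/R_k$ is a direct summand of a finite sum of copies of $M_{O_k}$.
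\end{enumerate}

\subsection{Passage from the $p$-adic group}\label{ss dictionary}
Consider the Bernstein component of $G_{n+1}\times G_n$ containing $\pi\boxtimes\pi'^\vee$. Let $\mathcal B$ be the coordinate ring of the torus of unramified characters of its Levi subgroup. Inducing the cuspidal datum tensored with $\mathcal B$ gives a projective generator $\mathcal P$. The algebra $\mathcal H=\mathrm{End}(\mathcal P)$ is finite over the Bernstein center.

By \cite{BuK99}, $\mathcal H$ is Morita equivalent to a tensor product of affine Hecke algebras of type A. By \cite{BrK09,Ro08}, its completion at our cuspidal support is therefore Morita equivalent to $\widehat R$. These equivalences respect parabolic induction and unramified twists. We apply $\theta$ to the factor $G_n$ before using them. They then have the following properties (see also \cite{Ar96,Kat14}).

\begin{enumerate}
\item[(D1)] $\St(\m)\boxtimes\St(\n)^\vee$ corresponds to $S_{O(\m,\n)}$.
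\item[(D2)] For $O=O(\m,\n)$, let $\Lambda_O$ be the algebraic family
\[ \big(\times_{\Delta\in\m}\nu^{s_\Delta}\St(\Delta)\big)\boxtimes\theta\big(\times_{\Delta'\in\n}\nu^{s_{\Delta'}}\St(\Delta')\big) \]
through $\lambda(\m)\boxtimes\theta(\lambda(\n))$. Its completion at the origin corresponds to $\widehat M_O$. The variable $z_\Delta$ is a local coordinate at $s_\Delta=0$, given by the same function of $s_\Delta$ for all segments built on one inertial class of cuspidal representations.
\end{enumerate}
Note that $\theta(\lambda(\n))$ is again a standard module.

\section{Wheel conditions and rigidity}\label{s wheel}

\subsection{Wheel conditions}
\begin{definition}\label{def wheel}
The \emph{wheels} of a word $w$ are the linear subspaces
\begin{align*}
X_i=X_j=Y_k&\qquad(i<j,\ \ \rho_j=\nu\rho_i,\ \ \rho'_k=\nu^{1/2}\rho_i),\\
Y_i=Y_j=X_k&\qquad(i<j,\ \ \rho'_j=\nu\rho'_i,\ \ \rho_k=\nu^{1/2}\rho'_i).
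\end{align*}
The \emph{wheel module} $\mathbb W\subset\Gamma$ consists of the sums $\sum_w f_w1_w$ in which each $f_w$ vanishes on all wheels of $w$.
\end{definition}

For $O=O(\m,\n)$, put
\[ \varepsilon_O=\prod_{\Delta\in\m,\ \Delta'\in\n}(z_\Delta-z_{\Delta'})^{|\nu^{1/2}\Delta\cap\Delta'|-h(\Delta,\Delta')}\in A_O. \]

\begin{lemma}\label{lem wheel}
For a word $w$ and $f\in\C[[X,Y]]$, the following are equivalent:
\begin{enumerate}
\item $u\otimes f1_w\in\varepsilon_O(\widehat M_O\otimes_{\widehat R}\widehat\Gamma)$ for all $O$ and all $u\in\widehat M_O$;
\item $\varepsilon_O$ divides $\sigma(f)$ for all $O$ and all shuffles $\sigma$ of $O$ into $w$;
\item $f$ vanishes on all wheels of $w$.
\end{enumerate}
In particular, $\mathbb W$ is an $R$-submodule of $\Gamma$.
\end{lemma}

\begin{proof}
$(1)\Leftrightarrow(2)$. Invert the differences between variables of $\m$, and those between variables of $\n$. They are prime to $\varepsilon_O$, so this does not affect divisibility by $\varepsilon_O$. By (M1), $M_Oe_w$ now has a basis of eigenvectors $u_\sigma$. We have
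\[ u_\sigma\otimes f1_w=\sigma(f)\gamma_\sigma,\qquad \gamma_\sigma=u_\sigma\otimes1_w. \]
Over the fraction field, $u_\sigma$ generates $M_O$, so $\gamma_\sigma\neq0$. Both $M_O$ and $\Gamma$ are external tensor products over $V$ and $V'$. Taking $u_\sigma$ to be a pure tensor, $\gamma_\sigma$ is a function of the variables of $\m$ times a function of those of $\n$. Hence it is prime to $\varepsilon_O$, and the equivalence follows.

$(2)\Rightarrow(3)$. For a wheel $X_i=X_j=Y_k$, take the shuffle in which the letters $i,j$ form one segment and all other segments are singletons. Then (2) shows that $X_i-Y_k$ divides $f|_{X_i=X_j}$. The other type of wheel is treated in the same way.

$(3)\Rightarrow(2)$. Fix $\Delta\in\m$ and $\Delta'\in\n$ with $\nu^{1/2}\Delta\cap\Delta'\neq\emptyset$. Take the longest chain of letters which alternates between $\Delta$ and $\Delta'$ and increases by $\nu^{1/2}$ at each step. Let $t_0,\ldots,t_k$ be the variables that $\sigma$ assigns to these letters.

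The number of steps from $\Delta$ to $\Delta'$ is $|\nu^{1/2}\Delta\cap\Delta'|$. Also $h(\Delta,\Delta')=1$ exactly when the chain starts in $\Delta$ and ends in $\Delta'$. So the exponent of $z_\Delta-z_{\Delta'}$ in $\varepsilon_O$ is $\lfloor k/2\rfloor$.

Complete the differences $d_i=t_i-t_{i-1}$ to a system of linear coordinates. Each locus $d_i=d_{i+1}=0$ is a wheel, so every monomial of $f$ is divisible by $d_i$ or $d_{i+1}$. Each monomial therefore has degree at least $\lfloor k/2\rfloor$ in $d_1,\ldots,d_k$. Since $\sigma(d_i)=\pm(z_\Delta-z_{\Delta'})$, we obtain (2).
\end{proof}

\subsection{Rigidity}
\begin{lemma}\label{lem central}
If $O'\not\subset\overline O$, there is $c\in\mathcal Z$ whose image in $A_{O'}$ is zero and whose image in $A_O$ is non-zero and prime to $\varepsilon_O$.
\end{lemma}

\begin{proof}
Write $O=C_1\times C_2$ and $O'=C'_1\times C'_2$, and assume by symmetry that $C'_1\not\subset\overline{C_1}$. Let $T_1$ and $T'_1$ be the first factors of $T_O$ and $T_{O'}$. Take $z\in\mathrm{Lie}\,T_1$ with distinct coordinates.

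An element of $E_V$ commuting with $z$ preserves the space of each Jordan block, and so lies in $\overline{C_1}$. Hence $z$ is not conjugate to an element of $\mathrm{Lie}\,T'_1$. The image of $\mathrm{Lie}\,T'_1$ in the space of semisimple classes is closed. So some invariant polynomial $c$ on $\bigoplus_\rho\mathfrak{gl}(V_\rho)$ vanishes on it but not at $z$. The image of $c$ in $A_O$ is non-zero and involves only the variables of $\m$.
\end{proof}

\begin{proposition}\label{prop rigid}
Let $\zeta:\mathcal Y\to\widehat\Gamma$ be a homomorphism of left $\widehat R$-modules. Assume that, for every orbit $O$,
\begin{equation}\tag{$*$}
\widehat M_O\otimes\mathcal Y\to\widehat M_O\otimes\widehat\Gamma\cong\widehat A_O\quad\text{is injective, with image }\varepsilon_O\widehat A_O.
\end{equation}
Then $\zeta$ is an isomorphism onto $\widehat{\mathbb W}$.
\end{proposition}

\begin{proof}
Consider the right modules $M$ for which $1_M\otimes\zeta$ is injective. This class is closed under sums and summands. It is closed under extensions because $\widehat\Gamma$ is flat. By (M3) it contains $\widehat R$, so $\zeta$ is injective. The image lies in $\widehat{\mathbb W}$ by $(*)$ and Lemma \ref{lem wheel}.

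Put $\Gamma_k=\widehat R_k\otimes\widehat\Gamma\subset\widehat\Gamma$. Since $\Gamma_N=0$, it suffices to show that every $f\in\widehat{\mathbb W}\cap\Gamma_{k-1}$ lies in $\zeta(\mathcal Y)+\Gamma_k$. Let $O=O_k$. Multiplying the elements given by Lemma \ref{lem central} for $O_1,\ldots,O_{k-1}$, we get $c\in\mathcal Z\cap R_{k-1}$ whose image in $A_O$ is prime to $\varepsilon_O$.

For any homomorphism $\varphi:\widehat R_{k-1}\to\widehat M_O$, centrality of $c$ gives
\[ c\cdot(\varphi\otimes1)(f)=\varphi(c)\otimes f. \]
The right side is divisible by $\varepsilon_O$, by Lemma \ref{lem wheel}. Hence so is $(\varphi\otimes1)(f)$, which therefore comes from $\widehat M_O\otimes\mathcal Y$. By (M3), the class of $f$ in $\Gamma_{k-1}/\Gamma_k$ comes from $(\widehat R_{k-1}/\widehat R_k)\otimes\mathcal Y$. Lifting to $\widehat R_{k-1}\otimes\mathcal Y$ completes the proof.
\end{proof}

\part{Proof of the Ext formula}

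\section{The wheel module from Rankin--Selberg integrals}\label{s rs}

\subsection{Results used}
Let $q_F$ be the cardinality of the residue field.
\begin{enumerate}
\item[(R1)] Let $\times_i\delta_i$ and $\times_j\delta'_j$ be representations of $G_{n+1}$ and $G_n$ with essentially square-integrable factors. The Rankin--Selberg integrals of their Whittaker functions lie in $\prod_{i,j}L(s,\delta_i\times\delta'_j)\cdot\C[q_F^{\pm s}]$. They span this space if both products are standard modules \cite[Sections 2, 3, 8, 9]{JPSS83}, \cite{CPS17}.
\item[(R2)] By \cite[Section 8]{JPSS83},
\[ L(s,\St([a,b]_\rho)\times\St([c,d]_{\rho'})^\vee)=\prod_{j=0}^{\min(b-a,\,d-c)}L(s,\nu^{b-j}\rho\times(\nu^c\rho')^\vee). \]
The poles of $L(s,\rho\times\rho'^\vee)$ are simple, and occur exactly where $\rho'\cong\nu^s\rho$. Thus $L(s,\St(\Delta)\times\St(\Delta')^\vee)$ has a pole of order $h(\Delta,\Delta')$ at $s=1/2$.
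\item[(R3)] For standard modules $\lambda$ of $G_{n+1}$ and $\lambda'$ of $G_n$, the space of coinvariants $(\lambda\otimes\lambda')_{G_n}$ is one-dimensional \cite[Theorem 1.1]{Ch23}.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm wheel}}
Embed $G_n$ diagonally in $G_{n+1}\times G_n$. Let $\Pi$ run over the Bernstein component of Section \ref{ss dictionary}.

\medskip\noindent\textbf{Step 1: Two modules.}
The restriction of $\mathcal P$ to the closed subgroup $G_n$ is projective. Hence, with $\mathcal X=\mathcal P_{G_n}$,
\begin{equation}\label{eq homology}
H_i(G_n,\Pi)=\Tor_i^{\mathcal H}(\Hom(\mathcal P,\Pi),\mathcal X).
\end{equation}
For $\Pi=\pi\boxtimes\pi'^\vee$, the dual of the left side is $\Ext^i_{G_n}(\pi,\pi')$.

We claim that $\mathcal X$ is finitely generated. Write $\mathcal P=\mathcal P_1\boxtimes\mathcal P_2$ and $\mathcal B=\mathcal B_1\otimes\mathcal B_2$. The layers of the BZ filtration of $\mathcal P_1|_{G_n}$ are products of $\nu^{1/2}\mathcal P_1^{(k)}$ with Gelfand--Graev representations \cite{BZ77}. By Leibniz's rule, $\mathcal P_1^{(k)}$ is finitely generated over $\mathcal B_1[G_{n+1-k}]$. The Bernstein components of a Gelfand--Graev representation are finitely generated \cite{BH03}, and parabolic induction preserves finite generation. So each Bernstein component of $\mathcal P_1|_{G_n}$ is finitely generated over $\mathcal B_1[G_n]$. As $\mathcal P_2$ is $\mathcal B_2$-admissible, $\mathcal X$ is finite over $\mathcal B$, and hence over the Bernstein center.

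Let $U_n\subset G_n$ be the upper unitriangular subgroup. Let $\Wh(\Pi)$ be the coinvariants for a generic character of $U_{n+1}\times U_n$ that is trivial on the diagonal $U_n$. The functor $\Wh$ is exact, and $\Wh(\mathcal P)$ is free of rank one over $\mathcal B$. So $\Wh(\mathcal P)$ is a finitely generated projective $\mathcal H$-module. With our cuspidal support, only the open orbit gives a generic representation, and its Whittaker space is a line. The completion of $\Wh(\mathcal P)$ therefore corresponds to $\widehat\Gamma$.

\medskip\noindent\textbf{Step 2: A natural map $\Pi_{G_n}\to\Wh(\Pi)$.}
For $v\in\Pi$, let $[v]$ be its class in $\Wh(\Pi)$, and put
\[ \Psi(v)=\sum_kT^k\int_{g\in U_n\backslash G_n,\ \mathrm{val}\det g=k}[gv]\,dg\ \in\ \Wh(\Pi)((T)). \]
By smoothness of $v$, each integrand has compact support, and it is zero for $k\ll0$. This is the Rankin--Selberg integral, with $T=q_F^{1/2-s}$.

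Let $D(T)=\prod L(s,\rho\times\rho')^{-1}$, where $\rho$ and $\rho'$ run over the cuspidal supports of the two factors of an irreducible $\Pi$. Its coefficients are regular functions of the cuspidal support, so they lie in the Bernstein center.

We claim that $D(T)\Psi(v)$ is always a Laurent polynomial. It suffices to treat $\Pi=\mathcal P$, where its coefficients are regular functions on a complex torus. By (R1), all but finitely many of them vanish at any given point. A complex torus is not a countable union of proper closed subvarieties, so all but finitely many vanish identically.

Since $\Psi(gv)=T^{-\mathrm{val}\det g}\Psi(v)$, evaluating $D(T)\Psi(v)$ at $T=1$ gives a natural map $\zeta:\Pi_{G_n}\to\Wh(\Pi)$. Take $\Pi=\mathcal P$, complete, and apply the Morita equivalence. We obtain a map $\zeta:\widehat{\mathcal X}\to\widehat\Gamma$ of $\widehat R$-modules.

\medskip\noindent\textbf{Step 3: Check $(*)$.}
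By (D2), the map in $(*)$ is the completion at the origin of $\zeta:(\Lambda_O)_{G_n}\to\Wh(\Lambda_O)$. Its source is a cyclic $\widehat A_O$-module, by Step 1, (R3) and Nakayama's lemma. Put
\[ D_O(T)=\prod_{\Delta\in\m,\ \Delta'\in\n}L(s+s_\Delta-s_{\Delta'},\St(\Delta)\times\St(\Delta')^\vee)^{-1}. \]
By the argument of Step 2, $D_O(T)\Psi(v)$ is a Laurent polynomial for every $v\in\Lambda_O$. By the second assertion of (R1), it specializes to $1$ at the origin for some $v$. So its values at $T=1$ generate the unit ideal of $\widehat A_O$.

By (R2), $D/D_O$ is a product of factors $L(s+s_\Delta-s_{\Delta'},\rho\times\rho'^\vee)^{-1}$ with $\rho\in\Delta$ and $\rho'\in\Delta'$. At $T=1$, such a factor is a unit unless $\rho'\cong\nu^{1/2}\rho$. In that case it is a unit times $z_\Delta-z_{\Delta'}$. For given $\Delta,\Delta'$, this happens for exactly $|\nu^{1/2}\Delta\cap\Delta'|-h(\Delta,\Delta')$ factors. The image of the map in $(*)$ is thus $\varepsilon_O\widehat A_O$. A non-zero map from a cyclic module to the domain $\widehat A_O$ is injective, so $(*)$ holds.

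Proposition \ref{prop rigid} gives $\widehat{\mathcal X}\cong\widehat{\mathbb W}$. The theorem follows from (\ref{eq homology}), (D1) and flatness of completion. \qed

\section{The wheel module from the branching complex}\label{s geom}

\subsection{Comparison}
Put $\mathbb X=\Ext^*(K,L)$, a left $R$-module.

\begin{proposition}\label{prop geom}
The mixed Hodge structure on $\Ext^j(K,L)$ is pure of weight $j$. Moreover, $\widehat{\mathbb X}\cong\widehat{\mathbb W}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Filter by orbits.}
For an orbit $\iota:O\hookrightarrow E$, put
\[ N_O=\Ext^*(\iota_!\Q_O,L)=H^*_\cG(O,\iota^!L). \]
The costalks of $L$ are even and pure, by Verdier duality, and the stabilizers are connected. So $N_O$ vanishes in odd degrees and is pure of weight $j$ in degree $j$.

We have $K|_O=\Q_O[-2h(O)](-h(O))$. By parity, the long exact sequences of the stratification break into short exact sequences. Hence $\mathbb X$ is filtered by the $N_O$, each occurring once up to shift and twist, and it is pure. The module $\Gamma$ has a filtration of the same kind.

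Restriction from $E\times H$ to $Z$ gives a morphism $\Q_E[-2\dim H](-\dim H)\to K$, and so a filtered map $\zeta:\mathbb X\to\Gamma$. On $N_O$, it is multiplication by the Euler class of the vector bundle $(O\times H)/p^{-1}(O)$. Counting the weights of $T_O$ shows that this class is $\pm\varepsilon_O\in H^*_\cG(O)\subset A_O$.

\medskip\noindent\textbf{Step 2: Orthogonality.}
By support, every composition factor $S_{O''}^*$ of $N_{O'}$ has $O'\subset\overline{O''}$. The map $P_{O'}\to N_{O'}$ is surjective, by the parity argument of Step 1 applied to $\IC(O')$. So $N_{O'}$ has simple head $S_{O'}^*$.

The graded dual of $\overline M_O\otimes_RN_{O'}$ is $\Hom_R(\overline M_O,N_{O'}^*)$. The image of a non-zero homomorphism has head $S_O$ and socle $S_{O'}$. Together with (M2), this forces $O=O'$. Also, $\overline M_O\otimes N_O$ is a quotient of $\overline M_O\otimes P_O=\C$. By the graded Nakayama lemma, $M_O\otimes N_{O'}=0$ for $O'\neq O$, and $M_O\otimes N_O$ is cyclic over $A_O$.

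\medskip\noindent\textbf{Step 3: Check $(*)$.}
By Step 2 and right exactness, $M_O\otimes N_O$ surjects onto both $M_O\otimes\mathbb X$ and $M_O\otimes\Gamma\cong A_O$. The second surjection is an isomorphism, since its source is cyclic. The composite
\[ M_O\otimes N_O\twoheadrightarrow M_O\otimes\mathbb X\longrightarrow M_O\otimes\Gamma\cong M_O\otimes N_O \]
is induced by the action of the Euler class on $N_O$.

A generic element of $\mathrm{Lie}\,T_O$ is determined, up to permuting equal segments of $\m$ or of $\n$, by its eigenvalues on the spaces $V_\rho$ and $V'_\rho$. So $H^*_\cG(O)$ lies in the fraction field of the image of $\mathcal Z$. The ring $\mathcal Z$ acts in the same way through either tensor factor, and the tensor product is torsion-free. The composite is therefore multiplication by $\pm\varepsilon_O$. This proves $(*)$, and Proposition \ref{prop rigid} applies.
\end{proof}

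\subsection{Proof of Theorem \ref{thm main}}
Weights of mixed Hodge modules define a weight structure on the derived category of the stack $E/\cG$ \cite{Bo10,Tu24}. In particular, a complex $C$ of weights $\leq0$ fits in a triangle $C\to C_0\to C'\to$, with $C_0$ pure of weight $0$ and $C'$ of weights $\leq0$. The complex $K^0=K$ has weights $\leq0$. So we obtain triangles
\[ K^i\to C_i\to K^{i+1}\to\qquad(i\geq0), \]
with $C_i$ pure of weight $0$ and $K^{i+1}$ of weights $\leq0$. The complex underlying $C_i$ is a sum of shifted intersection complexes. Hence $\Ext^*(C_i,L)$ is projective.

Suppose that $\Ext^j(K^i,L)$ is pure of weight $j$ for all $j$. This holds for $i=0$ by Proposition \ref{prop geom}. Since $L$ is pure of weight $0$, the group $\Ext^{j+1}(K^{i+1},L)$ has weights $\geq j+1$. So the connecting maps vanish, and
\[ 0\to\Ext^*(K^{i+1},L)\to\Ext^*(C_i,L)\to\Ext^*(K^i,L)\to0 \]
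is exact. The middle term is pure, because $C_i$ has pure stalks and each $N_O$ is pure. Hence the first term is pure too. By induction, $\Ext^*(C_\bullet,L)$ is a projective resolution of $\mathbb X$. By (\ref{eq mult}) and semisimplicity,
\begin{equation}\label{eq tor}
\dim\Tor_i^R(S_O,\mathbb X)=\sum_k\big[H^i(\pH^k(C_\bullet)):\IC(O)\big].
\end{equation}

Fix $k$, and write $F^j=\Gr_k\pH^j$, a cohomological functor. We have $F^j(K^i)=0$ for $j<k$, and $F^j(C_i)=0$ for $j\neq k$. The triangles thus give exact sequences
\[ 0\to F^k(K^i)\to\pH^k(C_i)\to F^k(K^{i+1})\to F^{k+1}(K^i)\to0, \]
and isomorphisms $F^j(K^{i+1})\cong F^{j+1}(K^i)$ for $j>k$. It follows that $H^0(\pH^k(C_\bullet))=F^k(K)$, and that for $i\geq1$,
\[ H^i(\pH^k(C_\bullet))\cong F^{k+1}(K^{i-1})\cong F^{k+i}(K). \]
Substitute this in (\ref{eq tor}), and apply Proposition \ref{prop geom} and Theorem \ref{thm wheel}. \qed

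\subsection{A graded Euler characteristic}
Let $q$ be an indeterminate. Define a function $\mathsf P_O$ on the set of orbits by
\[ \mathsf P_O(O')=\sum_i\dim H^{2i-\dim O}(\IC(O))_{x}\;q^i\qquad(x\in O'). \]
Its values are Kazhdan--Lusztig polynomials \cite{Ze85}, and they form a unitriangular matrix. So there are unique $\chi_O\in\mathbb Z[q]$ with $q^h=\sum_O\chi_O\mathsf P_O$.

\begin{corollary}\label{cor euler}
The total dimension of $\Ext^*_{G_n}(\pi,\pi')$ is at least the sum of the absolute values of the coefficients of $\chi_{O(\pi,\pi')}$.
\end{corollary}

\begin{proof}
The weight polynomial of a stalk is additive in triangles, and it equals $q^h$ for $K$. Hence
\[ \chi_O=\sum_{j,k}(-1)^{j-\dim O}\,[\Gr_k\pH^j(K):\IC(O)]\;q^{(k-\dim O)/2}. \]
Now apply Theorem \ref{thm main}.
\end{proof}

\part{Proof of the criterion for Arthur type representations}

In this part, $\pi$ and $\pi'$ are as in Theorem \ref{thm arthur}. To a factor $u_\rho(a,b)$, attach the set
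\[ I=\{a-b+1,a-b+3,\ldots,a+b-1\}\subset\mathbb Z_{>0}, \]
and put $I^-=\{y:y-1,\,y+1\in I\}$. These sets list the constituents of $[a]\otimes[b]$ and $[a]\otimes[b-1]$. Write
\[ \langle y_1,y_2\rangle=[-(y_1-1)/2,\ (y_2-1)/2]_\rho. \]
The segments of $u_\rho(a,b)$ are $\langle 2a-y,y\rangle$ for $y\in I$.

For a fixed $\rho$, let $I_1,I_2,\ldots$ be the sets attached to the factors of $\pi$, and $J_1,J_2,\ldots$ those attached to the factors of $\pi'$. Condition (\ref{eq criterion}) says that, for all $\rho$ and $y$,
\begin{equation}\label{eq local}
\#\{i:y\in I_i^-\}\leq\#\{j:y\in J_j\},\qquad \#\{j:y\in J_j^-\}\leq\#\{i:y\in I_i\}.
\end{equation}

\section{Necessity}
Suppose that some Ext group is non-zero. The layers of the right BZ filtration contribute the groups $\Ext^*(\nu^{1/2}\pi^{(k)},{}^{(k-1)}\pi')$ \cite{CS21}. So, for some $k$, these two representations have composition factors with a common cuspidal support.

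For $y\geq1$, let $\delta$ be the multiplicity of $\nu^{y/2}\rho$ in this support minus that of $\nu^{y/2+1}\rho$. A segment contributes $1$ to $\delta$ if it ends at $\nu^{y/2}\rho$. It contributes $-1$ if it begins at $\nu^{y/2+1}\rho$, and $0$ otherwise.

The support is obtained by truncating the segments of $\nu^{1/2}\pi$ on the left. Hence $\delta\leq\#\{i:y\in I_i\}$.

It is also obtained by truncating segments of $\pi'$ on the right. In each Speh factor, only the lowest segment can be truncated, by the formula for derivatives of ladder representations \cite{LM14}. Since $a\geq b$, every segment begins at an exponent $\leq0$, so none contributes $-1$. Hence $\delta\geq\#\{j:y\in J_j^-\}$.

This proves the second inequality of (\ref{eq local}). The left BZ filtration gives a common cuspidal support for ${}^{(k)}\pi$ and $\nu^{1/2}\pi'^{(k-1)}$, for some $k$. The same argument then proves the first inequality. \qed

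\section{Sufficiency}
Assume (\ref{eq local}). By Corollary \ref{cor euler}, it suffices to prove that $\chi=\chi_{O(\pi,\pi')}$ is non-zero. This polynomial is a product over cuspidal lines. So we fix $\rho$, and keep only the $I_i$ of one parity and the $J_j$ of the other. The relation between the ranks of the two groups plays no further role.

\subsection{A lemma on rook placements}
Let $\mathcal I=\{(i,y):y\in I_i\}$ and $\mathcal J=\{(j,y):y\in J_j\}$, of sizes $r$ and $r'$. Put
\[ W=\prod_i\mathrm{Sym}(I_i)\times\prod_j\mathrm{Sym}(J_j),\qquad D_0=\{((i,y),(j,y'))\in\mathcal I\times\mathcal J:y>y'\}. \]
A \emph{rook placement} is a subset of $\mathcal I\times\mathcal J$ on which both projections are injective.

\begin{lemma}\label{lem rook}
There is a rook placement $A$ for which
\[ c(A):=\sum_{u\in W,\ A\subset uD_0}\mathrm{sgn}(u)\neq0. \]
\end{lemma}

\begin{proof}
Let $U$ be the vector space with basis $e_\alpha$, $\alpha\in\mathcal I\sqcup\mathcal J$. For generic complex numbers $z_{ij}$, put
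\[ \omega=\sum_{D_0}z_{ij}\,e_{(i,y)}\wedge e_{(j,y')}. \]
In the exterior algebra of $U$,
\[ \sum_{u\in W}\mathrm{sgn}(u)\,u(\exp\omega)=\sum_Ac(A)\prod_Az_{ij}\,e_{(i,y)}\wedge e_{(j,y')}. \]
Let $C\subset U^*$ be spanned by the differences $e^*_{(i,y+1)}-e^*_{(i,y-1)}$ for $y\in I_i^-$, and the analogous differences for the $J_j$. Let $\iota$ be contraction with a generator of $\bigwedge^{\mathrm{top}}C$. The group $W$ acts on this line by the sign. It acts trivially on $\bigwedge C^\perp$, which contains the image of $\iota$. Hence $\iota\circ u=\mathrm{sgn}(u)\iota$, and it suffices to show that $\iota(\exp\omega)\neq0$.

Contraction of $\omega$ with the difference indexed by $(i,y)$ gives $\sum_{j:\,y\in J_j}z_{ij}e_{(j,y)}$. The difference indexed by $(j,y)$ gives $\sum_{i:\,y\in I_i}z_{ij}e_{(i,y)}$. By (\ref{eq local}) and genericity, all these vectors are linearly independent. So $C$ meets the radical of the alternating form $\omega$ trivially.

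We can therefore choose a complement of the radical containing $C$, and a symplectic basis of it of which a subset spans $C$. In the dual coordinates, $\exp\omega=\prod_k(1+p_k\wedge q_k)$. Its contraction with any set of distinct vectors of the symplectic basis is non-zero.
\end{proof}

\subsection{Proof of sufficiency}
Write $\doteq$ for equality up to a non-zero factor in $\Q(q)$.

\medskip\noindent\textbf{Step 1: Set up notations.}
Number the $I_i$ so that their minima are non-decreasing, and likewise the $J_j$. The lexicographic orders identify $\mathcal I$ with $\{1,\ldots,r\}$ and $\mathcal J$ with $\{1,\ldots,r'\}$. Then $W$ is a parabolic subgroup of $\mathfrak S=S_r\times S_{r'}$. Let $w_1$ and $w_0$ be the longest elements of $W$ and $\mathfrak S$.

List the elements of all the $I_i$ as $y_1\leq\cdots\leq y_r$, and those of the $J_j$ as $y'_1\leq\cdots\leq y'_{r'}$. Let $W'\subset\mathfrak S$ be the stabilizer of these lists. Let $d\in\mathfrak S$ send each element of $\mathcal I$ or $\mathcal J$ to its position in the list, with ties broken by the index $i$ or $j$. Then $d^{-1}$ is the shortest element of $Wd^{-1}W'$, and
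\[ D:=dD_0=\{(k,l):y_k>y'_l\}. \]

For $w=(v,v')\in\mathfrak S$, let $O_w$ be the orbit with segments $\langle y_{v(k)},y_k\rangle$ in $V$ and $\langle y'_{v'(l)},y'_l\rangle$ in $V'$. The definition of $h$ gives
\begin{equation}\label{eq h}
h(O_w)=\#\{(k,l):y_{v(k)}>y'_{v'(l)},\ y_k<y'_l\}=|D\setminus wD|.
\end{equation}

In the Hecke algebra of $\mathfrak S$ over $\Q(q)$, put $t_w=q^{-\ell(w)}T_w$ and $\bar t_w=(t_{w^{-1}})^{-1}$. Then $t_{ww_0}=\bar t_wt_{w_0}$. Put
\[ \mathbf a=\sum_{u\in W}\mathrm{sgn}(u)\bar t_u\ \doteq\ \sum_{u\in W}\mathrm{sgn}(u)t_u. \]
This is a multiple of the sign idempotent of $W$. Let $\phi$ be the linear form with $\phi(\bar t_w)=q^{h(O_w)}$.

\medskip\noindent\textbf{Step 2: Show that $\chi\doteq\phi(t_d\,\mathbf a\,\bar t_{d^{-1}})$.}
We specialize $q$ to prime powers and work over $\mathbb F_q$. The orbits $O_w$ form the open subset where the arrows are injective above the middle degree ($\rho$ or $\nu^{1/2}\rho$, according to parity) and surjective below it. A point of this subset is determined up to isomorphism by its middle spaces, filtered by the kernels and by the images of the powers of the operators. Refine these filtrations to complete flags $F^-$ and $F^+$. Relative position $ww_0$ gives the orbit $O_w$.

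For a single Speh representation, the coefficient of its function $\mathsf P$ in a function $f$ is $\sum_u\mathrm{sgn}(u)f(u)$, summed over relative positions $u$. Indeed, its own function is the delta function at the identity. Every other $\mathsf P$ comes from a Schubert variety of positive dimension, or vanishes on the open subset, and so is invariant under some simple reflection.

For a product of Speh representations, first average $f$ over the block triangular operators with given diagonal blocks. Up to a power of $q$, this is the effect of Lusztig's restriction functor on trace functions. That functor sends $\IC(O)$ to a sum of shifted intersection complexes. The external product of the complexes of the Speh factors occurs there as often as the representation attached to $O$ occurs in their product \cite{Ar96,LNT03}. This product is irreducible \cite{Be84}. Hence, up to $\doteq$, we obtain $\chi$ by averaging $q^h$ and then taking the alternating sum over the relative positions $u\in W$ of the diagonal blocks.

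In this average, the middle space is the direct sum of the middle spaces of the blocks. We may take $F^-$ to be the interleaving of their flags $F_i^-$. The flag $F^+$ is then the interleaving of the $F_i^+$, moved by a uniformly random block unipotent matrix.

Let $F_0^\pm$ be the concatenation of the $F^\pm_i$. The pairs $(F^-,F_0^-)$, $(F_0^-,F_0^+)$ and $(F_0^+,F^+)$ have relative positions $d$, $u$ and $w_1d^{-1}w_0$. The block unipotent group fixes $F_0^+$, and is transitive on the flags in the last position. Also $\ell(du)=\ell(d)+\ell(u)$. So the relative position of $(F^-,F^+)$ has probability distribution $t_dt_ut_{w_1d^{-1}w_0}$, expanded in the basis $t_w$. The claim follows from
\[ t_{w_1d^{-1}w_0}=\bar t_{w_1}\bar t_{d^{-1}}t_{w_0},\qquad \mathbf a\,\bar t_{w_1}\doteq\mathbf a. \]

\medskip\noindent\textbf{Step 3: Express $\chi$ as a squared norm.}
Now put $q=1/Q$, with $Q$ a prime power. The group $\mathrm{GL}_r(\mathbb F_Q)\times\mathrm{GL}_{r'}(\mathbb F_Q)$ acts unitarily on the functions on $\mathbb F_Q^r\otimes\mathbb F_Q^{r'}$. Let $B$ be the product of the lower triangular subgroup of the first factor and the upper triangular subgroup of the second.

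For a simple reflection $s$, we have $(\bar t_s-1)(\bar t_s+Q^{-1})=0$. So the Hecke algebra acts on $B$-invariant functions, with $\bar t_w$ averaging over $BwB$. The adjoints of $\bar t_w$ and $t_w$ are $\bar t_{w^{-1}}$ and $t_{w^{-1}}$.

Let $\mathcal L$ be the coordinate subspace indexed by $D$, with characteristic function $\mathbf 1$. It is stable under $B$ and $W'$. By (\ref{eq h}),
\[ (\mathbf 1,\bar t_w\mathbf 1)=|\mathcal L\cap w\mathcal L|=|\mathcal L|\,\phi(\bar t_w). \]
Since $\mathbf a$ is self-adjoint and $\mathbf a^2\doteq\mathbf a$, Step 2 gives
\[ \chi\doteq(\mathbf a\,t_{d^{-1}}\mathbf 1,\ \xi),\qquad \xi:=\mathbf a\,\bar t_{d^{-1}}\mathbf 1. \]

\emph{Claim:} $\mathbf a\,\bar t_w\mathbf 1=0$ for $w<d^{-1}$ in the Bruhat order.

The double coset $WwW'$ is encoded by two matrices. For the factor $S_r$, the entry $M(w)_{i,y}$ counts the $k$ with $y_k=y$ that $w$ sends to the $i$-th block. The factor $S_{r'}$ is treated in the same way.

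Suppose that some entry is at least $2$. Up to a scalar, we may replace $w$ by the shortest element of its double coset. Then $\bar t_s\bar t_w=\bar t_w\bar t_{s'}$ for some simple reflections $s\in W$ and $s'\in W'$. Since $\mathbf a\bar t_s=-Q^{-1}\mathbf a$ and $\bar t_{s'}\mathbf 1=\mathbf 1$, we get $\mathbf a\bar t_w\mathbf 1=0$.

Suppose instead that all entries are $0$ or $1$. The $i$-th row of $M(d^{-1})$ is the characteristic function of $I_i$. As $w\leq d^{-1}$, each sum $\sum_{i\leq i_0,\,y\leq y_0}M(w)_{i,y}$ is at least the corresponding sum for $d^{-1}$. Assume that the first $i-1$ rows of the two matrices agree. By our numbering, these rows exhaust the columns $y<\min I_i$. The inequality then places all $|I_i|$ ones of the $i$-th row between $\min I_i$ and $\max I_i$. So the $i$-th rows agree too. By induction, $w\in Wd^{-1}W'$, contradicting the minimality of $d^{-1}$. This proves the claim.

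Now $t_{d^{-1}}$ is a non-zero multiple of $\bar t_{d^{-1}}$ plus a combination of the $\bar t_w$ with $w<d^{-1}$. Hence, for all but finitely many $Q$, the value $\chi(1/Q)$ is a non-zero multiple of $(\xi,\xi)$.

\medskip\noindent\textbf{Step 4: Show that $\xi\neq0$.}
Take $A$ from Lemma \ref{lem rook}, viewed as a matrix with entries $0$ and $1$. Choose a prime $\ell>\max(r,r',|c(A)|)$ and a large prime power $Q\equiv1\pmod\ell$. Let $N$ be the unipotent radical of $B$. Then
\[ |N|\,\xi(A)=\sum_{u\in W}\mathrm{sgn}(u)\,\#\{b\in N:bA\in ud^{-1}\mathcal L\}. \]
Since $A$ is a rook placement, it is fixed by a pair of diagonal matrices, each having distinct $\ell$-th roots of unity as entries. Conjugation by this pair preserves each set on the right, and its only fixed point in $N$ is the identity. So the cardinality of the set is congruent modulo $\ell$ to $1$ if $A\subset uD_0$, and to $0$ otherwise. Thus
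\[ |N|\,\xi(A)\equiv c(A)\not\equiv0\pmod\ell. \]
Hence $\xi\neq0$, and $\chi\neq0$ by Step 3. This completes the proof of Theorem \ref{thm arthur}. \qed

\end{document}
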